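\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\title{Closed tours and the conjugacy ratio of finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any finitely generated group that is not virtually abelian, and any finite generating set, we prove that the number of conjugacy classes meeting the ball of radius $n$ is $O(1/\log n)$ times the size of the ball. This proves the conjugacy ratio conjecture of Ciobanu, Cox and Martino. The implied constant depends only on the number of generators. The decay is polynomial for non-amenable groups, and for groups of purely exponential growth we obtain the optimal bound $O(1/n)$. We also prove the analogue of the conjecture for free homotopy classes of loops in closed Riemannian manifolds.
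\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $S$, which we always assume to contain the identity. Write $b(n)$ for the size of the ball of radius $n$, and $c(n)$ for the number of conjugacy classes that meet this ball. The \textit{conjugacy ratio} of $(G,S)$ is
\[
\mathrm{cr}_S(G)\coloneqq\limsup_{n\to\infty}\frac{c(n)}{b(n)}.
\]

For a finite group this is the probability that two random elements commute. It equals $1$ for abelian groups and $1/4$ for the infinite dihedral group, and it is positive for every virtually abelian group. In a non-abelian free group, on the other hand, $c(n)/b(n)$ is of order $1/n$.

Ciobanu, Cox and Martino \cite{CCM} conjectured that \textit{the conjugacy ratio is positive only if $G$ is virtually abelian}. They confirmed this for hyperbolic groups, for residually finite groups such that $b(n+1)/b(n)\to1$, and, with standard generators, for right-angled Artin groups and the lamplighter group $\Z/2\Z\wr\Z$. Tointon \cite{Tointon} treated conjugacy ratios along F\o lner sequences without assuming residual finiteness, and Gekhtman and Yang \cite{GY} estimated $c(n)$ in the presence of a contracting element. To our knowledge the conjecture has remained open in general, and also within the classes of solvable groups and of non-amenable groups.

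\subsection{Main results}
In this article we prove the conjecture, with a rate of convergence that is uniform over all groups.

\begin{thmx}[\;=\;Theorem \ref{thm: main}]\label{thm: A}
Let $G$ be a group that is not virtually abelian, with a finite generating set $S$. Then for every $n\ge2$,
\[
\frac{c(n)}{b(n)}\le\frac{42\log|S|}{\log n}.
\]
\end{thmx}

It follows that the upper limit defining $\mathrm{cr}_S(G)$ is always a limit, that it does not depend on $S$, and that it exceeds $5/8$ only for abelian groups (Corollary \ref{cor: limit}). The proof works at a single scale: if $c(n)\ge\varepsilon b(n)$ for one radius $n\ge|S|^{42/\varepsilon}$, then $G$ has an abelian subgroup whose index is bounded in terms of $\varepsilon$ and $|S|$ (Corollary \ref{cor: single scale}). This last statement has content for finite groups too.

The main step is an inequality that compares $c(n)$ with the size of a smaller ball.

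\begin{thmx}[\;=\;Theorems \ref{thm: opening} and \ref{thm: exponential}]\label{thm: B}
For any finitely generated group $G$ and any $r\ge1$, we have
\[
c(n)\le2\,b(n-r)\quad\text{whenever }n\ge2r\,b(r).
\]
If $G$ has exponential growth, then there is $\varepsilon>0$ such that $c(n)\le3\,b(n-r)$ whenever $n$ is sufficiently large and $b(r)\le\varepsilon n$.
\end{thmx}

In particular, $c(n)/b(n)$ decays polynomially in every non-amenable group. If the growth is \textit{purely exponential}, meaning that $b(n)\asymp\omega^n$ for some $\omega>1$, then $c(n)=O(\omega^n/n)$ (Corollary \ref{cor: exponential}). Upper bounds of this form were known under negative curvature assumptions \cite{CK,AC,GY}. We see that they follow from the growth function alone.

Our last result concerns metrics other than word metrics.

\begin{thmx}[see Theorem \ref{thm: geometric}]\label{thm: C}
Let $M$ be a closed connected Riemannian manifold. Let $P(T)$ be the number of free homotopy classes that contain a loop of length at most $T$, and let $V(T)$ be the volume of the ball of radius $T$ around a fixed point of the universal cover. Then $P(T)/V(T)\to0$ if and only if $\pi_1(M)$ is not virtually abelian.
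\end{thmx}

\subsection{Background and ideas of the proofs}
The conjugacy ratio is connected with several older subjects.
\begin{enumerate}
\item The function $c(n)$ is the group-theoretic counterpart of the number of closed geodesics, whose asymptotics in negative curvature were found by Margulis \cite{Margulis}. We refer to \cite{GS} for an overview of conjugacy growth.
\item A non-abelian finite group $G$ has at most $\frac58|G|$ conjugacy classes \cite{Gustafson}, and P.~M.~Neumann \cite{Neumann} described the finite groups with at least $\varepsilon|G|$ classes. Corollaries \ref{cor: single scale} and \ref{cor: limit} are versions of these results for balls.
\item Antol\'in, Martino and Ventura \cite{AMV} studied the proportion of commuting pairs in a ball, and Cox \cite{Cox} proposed the conjugacy ratio as a companion to it. The two quantities agree for finite groups. We make no claim about commuting pairs in infinite groups.
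\end{enumerate}

Two mechanisms have been used to show that $c(n)$ is small. The first one is that a word of length $n$ has $n$ cyclic permutations, and these tend to represent different elements when centralizers are small. The second one applies when balls are F\o lner sets. In that case most elements of a ball can be conjugated without leaving it, and subgroups of infinite index are negligible. Neither mechanism is available in an arbitrary group (see Subsection \ref{subsection: examples}).

Our argument has a loose resemblance to the work of Silva \cite{Silva} on dead ends in wreath products. There, word length is computed from the length of a traveling salesperson tour \cite{Parry}, and the main idea is to compare a closed tour with the open tours obtained by moving its endpoint. Over free products, Silva makes this comparison by cutting tours into \textit{petals} that can be modified one at a time. He also uses Warshall's Fuzz Lemma \cite{Warshall} to allow additive errors in the lengths of tours. We use similar terminology in a setting without lamps. None of the theorems of \cite{Silva} is needed.

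We regard a conjugacy class as a closed tour, that is, a cyclic word of length $n$. Deleting $r$ consecutive letters, with product $u$, leaves an open tour whose value $x$ lies in the ball of radius $n-r$. Many classes may lead to the same $x$, since an open tour can be closed in many ways. The new ingredient is to delete a segment that occurs many times. Its other occurrences survive, so \textit{every} class obtained by closing $x$ also has a tour in which $u$ is frequent. Hence, if $x$ can be closed in many ways, each of the resulting classes can be opened in many ways. A double counting argument then gives Theorem \ref{thm: B}.

For Theorem \ref{thm: A} we do this for $r=1,\dots,R$, where $R$ is of order $\log n$, and only for classes with few elements in the ball. If two values of $r$ lead to the same $x$, a decomposition into petals shows that one of the two tours can be shortened many times, and this is rare. Thus the ball contains $R$ disjoint sets, each of size comparable to the number of classes under consideration. The argument applies to classes with no representative deep inside the ball. The other classes are easy to count, and they are the only ones for which we use that $G$ is not virtually abelian.

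Section \ref{section: preliminaries} contains the notation and a counting lemma. We prove Theorem \ref{thm: B} and its consequences in Section \ref{section: opening}, and Theorem \ref{thm: A} in Section \ref{section: ratio}. In Section \ref{section: geodesics} we allow additive errors and deduce Theorem \ref{thm: C}.

\section{Preliminaries}\label{section: preliminaries}

\subsection{Groups}
Throughout, $S$ is a finite symmetric generating set of $G$ that contains the identity, and $d\coloneqq|S|$. The ball of radius $n$ is $B(n)=S^n$, so each of its elements is the value of a word of length exactly $n$. We have $b(n)=|B(n)|\le d^n$. The \textit{growth rate} is $\omega\coloneqq\lim_n b(n)^{1/n}$, and $b(n)\ge\omega^n$ by submultiplicativity. The word \textit{class} always means conjugacy class.

\begin{lemma}\label{lem: orbits}
Suppose that $G$ acts transitively on a set with at least $k$ points. Then every point $p$ has at least $k$ images under $B(k)$.
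\end{lemma}
\begin{proof}
The set of images of $p$ under $B(j)$ increases strictly with $j$ until it is the whole set.
\end{proof}

\subsection{Closed tours}
Fix integers $1\le r\le n$. A \textit{closed tour} is a word of length $n$ in $S$, considered up to cyclic permutation. We call its cyclic permutations \textit{rotations}. Their values all lie in $B(n)$ and belong to a single class $C$, and we speak of a closed tour of $C$. A class has a closed tour if and only if it meets $B(n)$.

\begin{definition}
An \textit{occurrence} of $u\in B(r)$ in a closed tour is a segment of $r$ cyclically consecutive letters whose product is $u$. For a class $C$ meeting $B(n)$, let $\mu_C^r(u)$ be the largest number of pairwise disjoint occurrences of $u$ in a closed tour of $C$, and put
\[
\Sigma_C^r\coloneqq\sum_{u\in B(r)}\mu_C^r(u).
\]
\end{definition}

The maximum may be attained by different tours for different elements $u$. By cutting any one tour into consecutive segments of length $r$, we get
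\begin{equation}\label{eq: sigma}
\Sigma_C^r\ge\lfloor n/r\rfloor.
\end{equation}

\begin{definition}\label{def: opening}
Suppose that $\mu_C^r(u)\ge1$. Take a closed tour of $C$ with $\mu_C^r(u)$ marked disjoint occurrences of $u$, and a rotation that ends with a marked occurrence. The value $x$ of its first $n-r$ letters is called an \textit{opening} of $(C,u)$ at scale $r$.
\end{definition}

Thus $xu\in C$, and $x$ is the value of a word of length $n-r$ with $\mu_C^r(u)-1$ disjoint occurrences of $u$.

\subsection{A counting lemma}
The next lemma is a weighted form of a standard comparison of degrees in bipartite graphs.

\begin{lemma}\label{lem: counting}
Let $\F$ be a finite set, with a number $\Sigma_C>0$ for each $C\in\F$. Let $P$ be a finite set of pairs $(C,u)$, with $C\in\F$, carrying weights $w(C,u)>0$. Let $x\colon P\to G$ be a map and $K>0$. Suppose that
\begin{enumerate}
\item for each $C\in\F$, the pairs with first entry $C$ have total weight at least $\Sigma_C/2$, and
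\item for each $(C,u)\in P$, the fiber of $x$ that contains $(C,u)$ has total weight at most $K\Sigma_C$.
\end{enumerate}
Then $|\F|\le2K|x(P)|$.
\end{lemma}
\begin{proof}
Let $W(y)$ be the total weight of the fiber over $y$. Then
\[
\frac{|\F|}{2}\le\sum_{(C,u)\in P}\frac{w(C,u)}{\Sigma_C}\le K\sum_{(C,u)\in P}\frac{w(C,u)}{W(x(C,u))}=K|x(P)|.\qedhere
\]
\end{proof}

\section{Opening closed tours}\label{section: opening}

We begin with three examples that show what can be expected in general. Then we prove the two parts of Theorem \ref{thm: B}.

\subsection{Examples}\label{subsection: examples}

\begin{example}\label{example: free}
In the free group $F_k$, $k\ge2$, with standard generators, we have $\omega=2k-1$ and $b(n)\asymp\omega^n$. There are at least $\omega^n/2$ cyclically reduced words of length $n$, and two of them are conjugate only if they differ by a rotation. Hence $c(n)\ge\omega^n/(2n)$. An inequality $c(n)\le3b(n-r)$ therefore forces $b(r)=O(n)$, so the range of $r$ in the second part of Theorem \ref{thm: B} is optimal up to the value of $\varepsilon$.
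\end{example}

\begin{example}
In $F_2\times\Z$, with the union of the standard generating sets, the subgroup $F_2$ has infinite index and contains a proportion of each ball that is bounded away from zero. Thus a set cannot be discarded just because it lies in a subgroup of infinite index.
\end{example}

\begin{example}
In $\Z^N\times F_2$, again with the union of the standard generating sets, fix $n$ and let $N\to\infty$. The proportion of central elements in $B(n)$ tends to $1$, and all rotations of a tour of a central element have the same value. In particular $c(n)/b(n)\to1$, so the bound in Theorem \ref{thm: A} has to depend on $|S|$.
\end{example}

\subsection{The opening inequality}

\begin{proposition}\label{prop: opening}
Let $1\le r\le n$ and $M\ge1$. Let $\F$ be a family of classes meeting $B(n)$ such that $\Sigma_C^r\ge2M\,b(r)$ for every $C\in\F$. For each $C\in\F$ and each $u\in B(r)$ with $\mu_C^r(u)>M$, choose any opening $x(C,u)$ at scale $r$. Then the chosen openings include at least $|\F|/2$ distinct elements of $B(n-r)$.
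\end{proposition}
\begin{proof}
We omit the superscript $r$. Let $P$ be the set of pairs in the statement, with weights $w(C,u)\coloneqq\mu_C(u)-M$. We check the hypotheses of Lemma \ref{lem: counting} with $K=1$. The pairs with first entry $C$ have total weight at least $\Sigma_C-M\,b(r)\ge\Sigma_C/2$, which is Condition (1).

Now fix $(C',u')\in P$ and put $y=x(C',u')$. Consider any $(C,u)\in P$ with $x(C,u)=y$. There is a word of length $n-r$ and value $y$ that has $\mu_C(u)-1$ disjoint occurrences of $u$. Append to it a word of length $r$ and value $u'$. Since $yu'\in C'$, the result is a closed tour of $C'$, and hence
\[
\mu_{C'}(u)\ge\mu_C(u)-1\ge w(C,u).
\]
Moreover $C$ is the class of $yu$, so each $u$ appears in at most one pair of the fiber over $y$. Summing over the fiber, we find that its weight is at most $\sum_u\mu_{C'}(u)=\Sigma_{C'}$. This is Condition (2).
\end{proof}

\begin{thm}\label{thm: opening}
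If $r\ge1$ and $n\ge2r\,b(r)$, then $c(n)\le2\,b(n-r)$.
\end{thm}
\begin{proof}
By Equation \eqref{eq: sigma}, Proposition \ref{prop: opening} applies with $M=1$ to the family of all classes meeting $B(n)$.
\end{proof}

\subsection{Groups of exponential growth}
The factor $r$ in the hypothesis of Theorem \ref{thm: opening} comes from overlaps between occurrences. In a group of exponential growth, the words with many overlaps are negligible.

\begin{thm}\label{thm: exponential}
Suppose that $\omega>1$. Then there is $\varepsilon>0$ such that, for all sufficiently large $n$ and all $r$ with $b(r)\le\varepsilon n$, we have $c(n)\le3\,b(n-r)$.
\end{thm}
\begin{proof}
Choose an integer $q\ge2$ with $d^{2/q}<\omega$, and put $\varepsilon=1/(2q^2)$. It suffices to consider the largest $r=r(n)$ such that $b(r)\le\varepsilon n$. Note that
\begin{equation}\label{eq: r}
r(n)\sim\frac{\log n}{\log\omega}.
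\end{equation}
By Proposition \ref{prop: opening}, at most $2b(n-r)$ classes meeting $B(n)$ satisfy $\Sigma_C^r\ge2b(r)$. We will show that there are at most $b(n-r)$ other classes.

Let $C$ be one of them, so that $\Sigma_C^r<n/q^2$. Order $S$, choose $g\in C\cap B(n)$, and let $v$ be the lexicographically least word of length $n$ with value $g$. Each factor of $v$ is the least word with its length and value. Consequently, distinct words of length $r$ that appear in $v$ have distinct values.

Call a word of length $r$ \textit{periodic} if it has a period at most $r/q$. There are at most $rd^{r/q}$ periodic words. Two appearances of a non-periodic word start more than $r/q$ letters apart, so by keeping every $q$-th appearance we obtain disjoint ones. It follows that at most $q\Sigma_C^r<n/q$ positions of $v$ are the start of a non-periodic factor of length $r$. Some residue class modulo $r$ contains fewer than $n/(qr)$ of these positions.

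Cut $v$ into blocks of length $r$ along this residue class, leaving at most $2r$ letters at the ends. The word $v$ is determined by the residue, the leftover letters, the set of non-periodic blocks, and the contents of the blocks. The number of possibilities is at most
\[
r\cdot d^{2r}\cdot2^{n/r}\cdot d^{n/q}\cdot\big(rd^{r/q}\big)^{n/r}=d^{2n/q}e^{o(n)}.
\]
For large $n$ this is smaller than $\omega^{n-r}\le b(n-r)$. Since $v$ determines $C$, we are done.
\end{proof}

\begin{corollary}\label{cor: exponential}
Suppose that $\omega>1$.
\begin{enumerate}
\item If $b(n)=O(\omega^n)$, then $c(n)=O(\omega^n/n)$.
\item Let $\kappa=\liminf_n b(n+1)/b(n)$ and $\alpha=\log\kappa/\log\omega$. Then $c(n)/b(n)\le n^{-\alpha+o(1)}$. If $G$ is non-amenable, then $\alpha>0$.
\item The geometric mean of $c(n)/b(n)$ over $N<n\le2N$ is at most $N^{-1+o(1)}$.
\end{enumerate}
\end{corollary}
\begin{proof}
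Let $r(n)$ be as above. In (1), the inequality $b(r(n)+1)>\varepsilon n$ gives $\omega^{-r(n)}=O(1/n)$, and so $c(n)=O(\omega^{n-r(n)})=O(\omega^n/n)$. In (2) we have $b(n-r(n))/b(n)\le(\kappa-o(1))^{-r(n)}$, and we apply Equation \eqref{eq: r}. F\o lner's criterion gives $\kappa>1$ when $G$ is non-amenable. For (3), use $r=r(N)$ for all $n$ in the range. Then
\[
\prod_{n=N+1}^{2N}\frac{c(n)}{b(n)}\le3^N\prod_{i=0}^{r-1}\frac{b(N-i)}{b(2N-i)}=3^N\omega^{-rN(1+o(1))},
\]
and Equation \eqref{eq: r} finishes the proof.
\end{proof}

\section{The conjugacy ratio of an arbitrary group}\label{section: ratio}

Theorem \ref{thm: opening} gives no decay at radii where $b(n-r)$ is comparable to $b(n)$. To treat all radii, we count separately the classes that meet a smaller ball and those that do not.

\subsection{Classes with a short representative}
The following lemma is a quantitative use of the classical fact that a finitely generated group with finite conjugacy classes is virtually abelian.

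\begin{lemma}\label{lem: deep}
Let $k\ge1$, and suppose that $G$ has no abelian subgroup of index at most $k^{1+2b(2k)}$. Then every finite set $E\subseteq G$ meets at most $\frac2k|B(k)EB(k)|$ classes.
\end{lemma}
\begin{proof}
Write $E^+=B(k)EB(k)$. By Lemma \ref{lem: orbits}, a class that meets $E$ and has more than $k$ elements has at least $k$ elements in $E^+$. There are at most $|E^+|/k$ such classes. It remains to prove that $|E'|\le|E^+|/k$, where $E'$ is the set of elements of $E$ with at most $k$ conjugates.

Let $H$ be the subgroup generated by the elements of $B(2k)$ that have at most $k^2$ conjugates. Its centralizer $C_G(H)$ has index at most $k^{2b(2k)}$, and $H\cap C_G(H)$ is abelian. Our hypothesis therefore implies that $[G:H]>k$. By Lemma \ref{lem: orbits}, there are $v_1,\dots,v_k\in B(k)$ such that the cosets $Hv_i$ are distinct.

Suppose that $gv_i=g'v_j$ with $g,g'\in E'$. Then $v_iv_j^{-1}=g^{-1}g'$ lies in $B(2k)$ and has at most $k^2$ conjugates. Hence it belongs to $H$, and $i=j$. Thus $E'v_1,\dots,E'v_k$ are disjoint subsets of $E^+$.
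\end{proof}

\subsection{Decomposition into petals}
Fix $n$ and $R\ge1$. We say that a class $C$ is \textit{small} if $1\le|C\cap B(n)|\le R$. The rotations of a tour of a small class return many times to the same value, and these returns cut the tour into petals.

\begin{lemma}\label{lem: petals}
Let $m\ge1$, let $C$ be a small class, and let $u\in B(r)$ satisfy $\mu_C^r(u)>R^2m$. Then $(C,u)$ has an opening $x$ at scale $r$ with the following property. If $u'\in B(r-1)$ and the class of $xu'$ is small, then the elements $g=xu$ and $\gamma=u^{-1}u'$ satisfy
\[
\gamma^jg\in B(n-j)\quad\text{for all }0\le j\le m.
\]
\end{lemma}
\begin{proof}
Take a closed tour of $C$ with $\mu_C^r(u)$ marked disjoint occurrences of $u$. Each marked occurrence ends a rotation, whose value lies in $C\cap B(n)$. As $C$ is small, some value $g$ is obtained from $N>Rm$ marked occurrences. We choose the opening $x=gu^{-1}$.

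Cut the tour after each of these $N$ occurrences, and call the resulting words $p_1,\dots,p_N$ the \textit{petals}. Each petal ends with an occurrence of $u$. Let $\pi_i$ be the value of $p_1\cdots p_i$, so that $\pi_N=g$. The rotation ending with $p_i$ has value $\pi_i^{-1}g\pi_i$, and by construction this is $g$. Hence every $\pi_i$ commutes with $g$.

Let $u'$ be as in the statement. To \textit{shorten} a petal means to replace its last $r$ letters by a word of length $r-1$ and value $u'$. This multiplies the value of the petal on the right by $\gamma$. If we shorten only $p_i$ in the word $p_1\cdots p_N$, we obtain the value
\[
(\pi_i\gamma\pi_i^{-1})\,g=\pi_i(\gamma g)\pi_i^{-1}.
\]
This element lies in $B(n)$ and is conjugate to $g\gamma=xu'$, whose class is small. Therefore $\pi_i\gamma\pi_i^{-1}$ takes at most $R$ values as $i$ varies. Since $N>Rm$, there are indices $i_0<i_1<\dots<i_m$ at which it takes the same value. In other words, $\pi_{i_0}^{-1}\pi_{i_l}$ commutes with $\gamma$ for $1\le l\le m$.

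Now consider the rotation that starts with $p_{i_0+1}$. Its value is $g$, and its prefix ending with $p_{i_l}$ has value $\pi_{i_0}^{-1}\pi_{i_l}$. Shortening the petals $p_{i_1},\dots,p_{i_j}$ in this rotation gives a word of length $n-j$ and value $\gamma^jg$.
\end{proof}

\subsection{Groups with positive conjugacy ratio}
The next estimate holds in every group.

\begin{proposition}\label{prop: shallow}
If $R\ge1$ is an integer and $n\ge4R^5\,b(R)\,b(2R)$, then
\[
c(n)-c(n-2R)\le\frac{4\,b(n)}{R}.
\]
\end{proposition}
\begin{proof}
Put
\[
J=R\,b(2R),\qquad m=2RJ,\qquad M=R^2m.
\]
The hypothesis says that $n\ge2MR\,b(R)$. We have to count the classes that meet $B(n)$ but not $B(n-2R)$. At most $b(n)/R$ of them are not small.

For $\gamma\in B(2R)$, define
\[
E_\gamma\coloneqq\big\{g\in B(n)\setminus B(n-2R)\ \big|\ \gamma^jg\in B(n-j)\text{ for all }0\le j\le m\big\}.
\]
The sets $\gamma^{2Ri}E_\gamma$, for $0\le i<J$, are contained in $B(n)$. They are also pairwise disjoint. Indeed, if $\gamma^{2Ri}g=\gamma^{2Ri'}g'$ with $g,g'\in E_\gamma$ and $i>i'$, then $g'=\gamma^{2R(i-i')}g\in B(n-2R)$, which is impossible. Hence $|E_\gamma|\le b(n)/J$, and at most $b(2R)b(n)/J=b(n)/R$ classes meet one of the sets $E_\gamma$.

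Let $\F$ be the family of the remaining classes: those that are small and meet neither $B(n-2R)$ nor any $E_\gamma$. We claim that $|\F|\le2b(n)/R$, which will finish the proof.

Let $1\le r\le R$. For each $C\in\F$ and each $u\in B(r)$ with $\mu_C^r(u)>M$, choose an opening as in Lemma \ref{lem: petals}, and let $X_r\subseteq B(n)$ be the set of these openings. Equation \eqref{eq: sigma} gives $\Sigma_C^r\ge2M\,b(r)$, so Proposition \ref{prop: opening} shows that
\[
|X_r|\ge|\F|/2.
\]

Suppose that $x\in X_r\cap X_{r'}$ with $r'<r$. Then $x$ was chosen for a pair $(C,u)$ at scale $r$ and for a pair $(C',u')$ at scale $r'$. We have $u'\in B(r-1)$, and $xu'$ lies in the small class $C'$. Put $g=xu\in C$ and $\gamma=u^{-1}u'\in B(2R)$. By Lemma \ref{lem: petals}, and because $C$ does not meet $B(n-2R)$, we get $g\in E_\gamma$. This contradicts $C\in\F$. The sets $X_1,\dots,X_R$ are therefore disjoint, and $R|\F|/2\le b(n)$.
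\end{proof}

\begin{thm}\label{thm: main}
Let $R\ge1$ be an integer, and suppose that $G$ has no abelian subgroup of index at most $R^{1+2d^{2R}}$. Then
\[
c(n)\le\frac{6\,b(n)}{R}\quad\text{for all }n\ge d^{6R}.
\]
In particular, if $G$ is not virtually abelian, then $c(n)/b(n)\le42\log d/\log n$ for all $n\ge2$.
\end{thm}
\begin{proof}
The group $G$ is not abelian, so $d\ge3$. Since $4R^5\le27^R$, we have $4R^5b(R)b(2R)\le d^{6R}$, and Proposition \ref{prop: shallow} applies. Lemma \ref{lem: deep}, with $k=R$ and $E=B(n-2R)$, gives $c(n-2R)\le2b(n)/R$. Adding the two bounds proves the first assertion.

For the second one, put $t=\log n/(6\log d)$. We must show that $c(n)/b(n)\le7/t$. This is trivial if $t\le7$. Otherwise we take $R=\lfloor t\rfloor\ge6t/7$.
\end{proof}

\begin{corollary}\label{cor: single scale}
Let $0<\varepsilon\le1$. If $c(n)\ge\varepsilon b(n)$ for some $n\ge d^{42/\varepsilon}$, then $G$ has an abelian subgroup whose index is bounded in terms of $\varepsilon$ and $d$ only.
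\end{corollary}
\begin{proof}
Apply Theorem \ref{thm: main} with $R=\lfloor6/\varepsilon\rfloor+1$, which satisfies $6/\varepsilon<R\le7/\varepsilon$.
\end{proof}

The virtually abelian case of the next statement is known \cite{AMV,CCM}. We include the short argument for completeness.

\begin{corollary}\label{cor: limit}
For every finitely generated group $G$, the sequence $c(n)/b(n)$ converges, and its limit does not depend on $S$. The limit is positive if and only if $G$ is virtually abelian, and it exceeds $5/8$ if and only if $G$ is abelian.
\end{corollary}
\begin{proof}
By Theorem \ref{thm: main} we may assume that $G$ is virtually abelian. Then $b(n+1)/b(n)\to1$ by Pansu's theorem \cite{Pansu}. Hence any two cosets of a subgroup $H$ have the same number of elements in $B(n)$ up to $o(b(n))$, and $|H\cap B(n)|/b(n)\to1/[G:H]$.

An infinite class meeting $B(n)$ has at least $k$ elements in $B(n+2k)$, for every $k$. So there are $o(b(n))$ such classes. The union $F$ of the finite classes is a subgroup of finite index. It is finitely generated, and thus $C_G(F)$ also has finite index. Let $Q$ be a transversal of $C_G(F)$. All conjugates of $g\in F$ are obtained by conjugating by $Q$, and their number is the inverse of the proportion of elements of $Q$ that commute with $g$. Consequently
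\[
c(n)=\sum_{g\in F\cap B(n)}\frac1{[G:C_G(g)]}+o(b(n)),\qquad
\lim_{n\to\infty}\frac{c(n)}{b(n)}=\frac1{|Q|}\sum_{h\in Q}\frac1{[G:C_F(h)]}.
\]
The limit is positive and independent of $S$, and it equals $1$ if $G$ is abelian. Otherwise the center has index at least $4$, and every non-central element contributes at most $1/2$ to the first sum. The limit is then at most $\frac14+\frac38=\frac58$.
\end{proof}

\subsection{Remarks}
We do not know whether the rate in Theorem \ref{thm: main} is optimal. By Example \ref{example: free}, no bound valid for all groups can be better than $O(1/n)$. Corollary \ref{cor: exponential} reaches this order for groups of purely exponential growth, and comes close to it on average for all groups of exponential growth.

\begin{question}
Does every finitely generated group that is not virtually abelian satisfy $c(n)=O(b(n)/n)$?
\end{question}

\section{Closed geodesics}\label{section: geodesics}

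In this section $G$ acts properly and cocompactly by isometries on a proper geodesic space $(X,\rho)$. Fix $o\in X$, and $D>0$ such that every point is within distance $D$ of the orbit $Go$. Put $|g|=\rho(o,go)$, and for the class $C$ of $g$ put $\ell(C)=\inf_{p\in X}\rho(p,gp)$. Define
\[
b_X(T)\coloneqq\#\{g\in G\mid|g|\le T\},\qquad c_X(T)\coloneqq\#\{C\mid\ell(C)\le T\}.
\]
We use the set $S=\{g\mid|g|\le2D+1\}$, and keep the notation $d$ and $B(r)$. Approximating points of a geodesic by points of the orbit shows that $S$ generates $G$, and more precisely that
\begin{equation}\label{eq: svarc}
\{g\mid|g|\le r+2D\}\subseteq B(r)\ \text{ for integers }r\ge1,\qquad b_X(T+1)\le d\,b_X(T)\ \text{ for }T\ge D.
\end{equation}

\begin{thm}\label{thm: geometric}
We have $c_X(T)/b_X(T)\to0$ if and only if $G$ is not virtually abelian.
\end{thm}

If $X$ is the universal cover of a closed Riemannian manifold and $G$ is its fundamental group, then $c_X(T)=P(T)$. A packing argument together with Equation \eqref{eq: svarc} gives $b_X(T)\asymp V(T)$ for large $T$. Thus Theorem \ref{thm: geometric} implies Theorem \ref{thm: C}.

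The new difficulty is that closing an open tour costs an additive constant. We absorb this cost by allowing tours of every length, with an exponential penalty for the excess.

\begin{proposition}\label{prop: geometric}
Suppose that $G$ is infinite. Then $c_X(T)-c_X(T-1)=o(b_X(T))$.
\end{proposition}
\begin{proof}
Let $\F$ be the family of classes with $T-1<\ell(C)\le T$, and put $\lambda=2d^2$. We claim that for each integer $r\ge8D+14$ and all sufficiently large $T$,
\begin{equation}\label{eq: annulus}
|\F|\le8\lambda^{4D}\cdot\#\{x\in G\mid T-2r<|x|\le T-r/4\}.
\end{equation}
The constant does not depend on $r$, and the sets on the right for $r,8r,8^2r,\dots$ are disjoint. Hence the claim implies the proposition.

A \textit{tour of length $L$} of $C\in\F$ is now a $1$-Lipschitz map $\sigma\colon\R\to X$ such that $\sigma(t+L)=g\sigma(t)$ for some $g\in C$ and all $t$. Necessarily $L>T-1$. An interval $[t,t+r]$ is an \textit{occurrence} of $u\in G$ if there is $h\in G$ with
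\[
\rho(\sigma(t),ho)\le D\quad\text{and}\quad\rho(\sigma(t+r),huo)\le D.
\]
Every interval of length $r$ is an occurrence of some $u$. Any element that occurs satisfies $|u|\le r+2D$, so there are at most $d^r$ such elements. Define
\[
\mu_C(u)\coloneqq\sup N\lambda^{T-L},\qquad\Sigma_C\coloneqq\sum_u\mu_C(u),
\]
where the supremum is over tours of $C$, of any length $L$, with $N$ marked occurrences of $u$ whose interiors are disjoint modulo $L$. It is finite because $N\le L/r$.

Each $C\in\F$ has a tour of length $T+1$, so $\Sigma_C\ge T/(2\lambda r)$ for $T\ge r$. Let $P$ be the set of pairs $(C,u)$ with
\[
\mu_C(u)\ge\theta\coloneqq\frac{T}{4\lambda rd^r},
\]
and give them the weights $w(C,u)=\mu_C(u)$. The other elements $u$ contribute at most $d^r\theta\le\Sigma_C/2$ to $\Sigma_C$. Thus Condition (1) of Lemma \ref{lem: counting} holds.

For $(C,u)\in P$, choose a marked tour $\sigma$ with $N\lambda^{T-L}\ge\mu_C(u)/2$. Then $N\ge\theta/(2\lambda)\ge2$ for large $T$. Let $e=L-T$. If $e\ge0$, the bounds $N\le L/r$ and $L/T\le1+e\le2^{e+1}$ give
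\[
\lambda^e\le8\lambda d^r\,2^{e+1},\quad\text{that is,}\quad d^{2e}\le32\,d^{r+2}\le d^{r+7}.
\]
In all cases, therefore, $L\le T+(r+7)/2$.

After shifting the parameter and translating $\sigma$ by an element of $G$, we may assume that $[-r,0]$ is marked, that $\rho(\sigma(0),o)\le D$, and that $\rho(\sigma(-r),u^{-1}o)\le D$. Let $g\in C$ satisfy $\sigma(t+L)=g\sigma(t)$, and define $x=x(C,u)\coloneqq gu^{-1}$. Then $\rho(\sigma(L-r),xo)\le D$. Since $r\ge8D+14$, we get
\[
|x|\le L-r+2D\le T-r/4\quad\text{and}\quad|x|\ge|g|-|u|>T-1-r-2D\ge T-2r.
\]

Suppose that $x(C',u')=x$ for some $(C',u')\in P$. The distance from $\sigma(L-r)$ to $xu'\sigma(0)$ is at most $r+4D$. Hence the restriction of $\sigma$ to $[0,L-r]$ extends to a tour of length $L+4D$ of the class $C'$ of $xu'$. This tour has $N-1\ge N/2$ marked occurrences of $u$, so that
\[
\mu_{C'}(u)\ge\frac N2\,\lambda^{T-L-4D}\ge\frac{w(C,u)}{4\lambda^{4D}}.
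\]
As before, $x$ and $u$ determine $C$. Summing over the fiber gives Condition (2) of Lemma \ref{lem: counting} with $K=4\lambda^{4D}$, and Equation \eqref{eq: annulus} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: geometric}]
Suppose that $G$ is not virtually abelian. Fix $k\ge1$ and an integer $m\ge(2k+1)(2D+1)$. Every class with $\ell(C)\le T-m$ meets the set $E=\{g\mid|g|\le T-m+2D+1\}$, and all elements of $B(k)EB(k)$ satisfy $|g|\le T$. Lemma \ref{lem: deep} gives $c_X(T-m)\le2b_X(T)/k$. Applying Proposition \ref{prop: geometric} $m$ times, we get $c_X(T)-c_X(T-m)=o(b_X(T))$. Thus $\limsup_T c_X(T)/b_X(T)\le2/k$ for every $k$.

Conversely, let $A$ be an abelian subgroup of finite index $i$, with coset representatives $h$ satisfying $|h|\le a$. Then at least $b_X(T-a)/i$ elements of $A$ satisfy $|g|\le T$, and each of them has at most $i$ conjugates. Hence $c_X(T)\ge b_X(T-a)/i^2$. By Equation \eqref{eq: svarc}, this is at least a positive multiple of $b_X(T)$ for large $T$.
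\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} Y.~Antol\'in and L.~Ciobanu, Formal conjugacy growth in acylindrically hyperbolic groups, \textit{Int. Math. Res. Not. IMRN} (2017), 121--157.

\bibitem{AMV} Y.~Antol\'in, A.~Martino and E.~Ventura, Degree of commutativity of infinite groups, \textit{Proc. Amer. Math. Soc.} \textbf{145} (2017), 479--485.

\bibitem{CCM} L.~Ciobanu, C.~G.~Cox and A.~Martino, The conjugacy ratio of groups, \textit{Proc. Edinb. Math. Soc.} \textbf{62} (2019), 895--911.

\bibitem{CK} M.~Coornaert and G.~Knieper, An upper bound for the growth of conjugacy classes in torsion-free word hyperbolic groups, \textit{Internat. J. Algebra Comput.} \textbf{14} (2004), 395--401.

\bibitem{Cox} C.~G.~Cox, The degree of commutativity and lamplighter groups, \textit{Internat. J. Algebra Comput.} \textbf{28} (2018), 1163--1173.

\bibitem{GY} I.~Gekhtman and W.~Yang, Counting conjugacy classes in groups with contracting elements, \textit{J. Topol.} \textbf{15} (2022), 620--665.

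\bibitem{GS} V.~Guba and M.~Sapir, On the conjugacy growth functions of groups, \textit{Illinois J. Math.} \textbf{54} (2010), 301--313.

\bibitem{Gustafson} W.~H.~Gustafson, What is the probability that two group elements commute?, \textit{Amer. Math. Monthly} \textbf{80} (1973), 1031--1034.

\bibitem{Margulis} G.~A.~Margulis, Applications of ergodic theory to the investigation of manifolds of negative curvature, \textit{Funct. Anal. Appl.} \textbf{3} (1969), 335--336.

\bibitem{Neumann} P.~M.~Neumann, Two combinatorial problems in group theory, \textit{Bull. London Math. Soc.} \textbf{21} (1989), 456--458.

\bibitem{Pansu} P.~Pansu, Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es, \textit{Ergodic Theory Dynam. Systems} \textbf{3} (1983), 415--445.

\bibitem{Parry} W.~Parry, Growth series of some wreath products, \textit{Trans. Amer. Math. Soc.} \textbf{331} (1992), 751--759.

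\bibitem{Silva} E.~Silva, Dead ends on wreath products and lamplighter groups, arXiv preprint (2022).

\bibitem{Tointon} M.~C.~H.~Tointon, Commuting probabilities of infinite groups, \textit{J. Lond. Math. Soc.} \textbf{101} (2020), 1280--1297.

\bibitem{Warshall} A.~D.~Warshall, Deep pockets in lattices and other groups, \textit{Trans. Amer. Math. Soc.} \textbf{362} (2010), 577--601.

\end{thebibliography}
\end{document}
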